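\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Kl}{Kl}

\begin{document}

\title[Subconvexity for twists of $GL(3)$ $L$-functions]{Large values of additive twists and\\ subconvexity for twists of $GL(3)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a Hecke-Maass cusp form $\pi$ for $SL(3,\mathbb Z)$. We give a short unconditional proof that
$$
L\left(\tfrac12,\pi\otimes\chi\right)\ll_{\pi,\varepsilon}M^{\frac34-\frac1{24}+\varepsilon}
$$
for every primitive Dirichlet character $\chi$ of conductor $M$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a Hecke-Maass cusp form $\pi$ for $SL(3,\mathbb Z)$, and write $\lambda(m,n)$ for its Fourier coefficients, scaled so that $\lambda(1,1)=1$ (see \cite{G}). For a primitive Dirichlet character $\chi$ of conductor $M$, the series
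$$
L(s,\pi\otimes\chi)=\sum_{n=1}^\infty\lambda(1,n)\chi(n)n^{-s}
$$
continues to an entire $L$-function of conductor $M^3$. Convexity bounds its central value by $M^{3/4+\varepsilon}$. Munshi \cite{Mu4} lowered the exponent by $1/1612$ when $M$ is prime and $\pi$ satisfies the Ramanujan and Ramanujan-Selberg conjectures. Our aim is a simple proof of his theorem. The argument needs none of these three hypotheses, and it gives a larger saving.

\begin{theorem}\label{mthm}
For $\pi$ as above, and any primitive character $\chi$ of conductor $M$, we have
$$
L\left(\tfrac12,\pi\otimes\chi\right)\ll_{\pi,\varepsilon}M^{\frac34-\frac1{24}+\varepsilon}.
$$
\end{theorem}

For prime $M$ there are several earlier improvements of \cite{Mu4}. Munshi \cite{Mu5} obtained the saving $1/308$ unconditionally. Holowinsky and Nelson \cite{HN} extracted from his method a formula for $\chi$ in terms of additive characters and twisted Kloosterman sums, and used it to save $1/36$. Theirs is the simplest earlier proof that we know, and it underlies the extensions in \cite{L}, \cite{KLMS}, \cite{Be} and \cite{Sc}. Sharma \cite{Sh} saved $1/32$ with the delta method and estimates from $\ell$-adic cohomology. We know of no better exponent for general $\pi$, though more is available for self-dual forms (see \cite{B}).

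We begin by expanding $\chi$ in additive characters and taking absolute values. This removes $\chi$ from the problem, and leaves the average size of
$$
A(\alpha)=\sum_{n}\lambda(1,n)e(n\alpha)V(n/N),\qquad N\approx M^{3/2},
$$
over the points $\alpha=x/M$. Parseval's identity recovers the convexity bound, so it is enough to show that $A(x/M)$ cannot be large too often. Given a large set of these points, we show that half of them lie within $1/N$ of a fraction $a/rs$ with $s$ small. For fixed $r$, any two such denominators have a small least common multiple. The Voronoi formula and a large sieve inequality for Kloosterman sums then bound $A$ in mean square at these points.

\begin{remark}
The proof owes much to \cite{HN}. The residues $t\,\overline{rs}$ and the divisor count of Section~\ref{approx} occur there. So does the sequence Voronoi, Cauchy, Poisson, Weil, with $r$ held fixed. Factorable moduli were used in a similar way in \cite{Mu0}. Kowalski, Lin, Michel and Sawin \cite{KLMS} showed that only the size of the Fourier transform of $\chi$ matters. They also noted that direct Fourier inversion would succeed if one had a pointwise bound $A(\alpha)\ll N^{2/3-\delta}$, which is not known.
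\end{remark}

\begin{remark}
There are two simplifications over \cite{HN}. First, we argue by positivity, and so have no use for the formula for $\chi$, the two amplifiers or the twisted Kloosterman sums. Positivity also lets us fit the denominators to the number of large values, which explains the better exponent. Second, \cite[Appendix A]{HN} estimates correlations of Kloosterman sums one prime power at a time, using $p$-adic stationary phase and Hensel's lemma, and the resulting gcd factors must then be averaged. Here one classical change of variables in $SL(2,\mathbb Z)$ reduces the correlation to ordinary Kloosterman sums, for all pairs of moduli at once. The zero frequency needs only orthogonality, and no degenerate cases have to be set aside.
\end{remark}

\section{The set up}

We write $e(x)=e^{2\pi ix}$ and $\hat F(\xi)=\int F(x)e(-x\xi)\,\mathrm dx$. The divisor function is $\tau$, and a star restricts a sum to reduced residues. The value of $\varepsilon>0$ may change from line to line. Implied constants may depend on $\pi$ and $\varepsilon$, and we may assume that $M$ is large. Each lemma is stated at the end of the computation that proves it.

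\subsection{Three standard facts}
Put
$$
\Kl(a,n;k)=\frac1{\sqrt k}\;\sideset{}{^\star}\sum_{x\bmod k}e\left(\frac{a\bar x+nx}{k}\right).
$$
The first fact is the Weil bound \cite[Corollary 11.12]{IK},
\begin{align}\label{weil}
|\Kl(a,n;k)|\leq\tau(k)\qquad\text{if }(a,k)=1.
\end{align}

The second is the Rankin-Selberg bound (see \cite[Remark 12.1.8]{G}),
\begin{align}\label{rs}
\sum_{n\leq X}|\lambda(1,n)|^2\ll X^{1+\varepsilon}.
\end{align}
We have $\lambda(n,1)=\overline{\lambda(1,n)}$ and the Hecke relation $\lambda(n,d)=\sum_{f|(n,d)}\mu(f)\lambda(n/f,1)\lambda(1,d/f)$. So Cauchy's inequality and \eqref{rs} give
\begin{align}\label{rs2}
\sum_{n,d\leq X}\frac{|\lambda(n,d)|^2}{nd}\ll X^\varepsilon\sum_{f\geq1}\frac1{f^2}\Bigl(\sum_{n\leq X}\frac{|\lambda(1,n)|^2}{n}\Bigr)^2\ll X^\varepsilon.
\end{align}
In particular $\lambda(n,d)\ll nd$.

The third is the Voronoi formula of Miller and Schmid \cite{MS}. We quote it from \cite[\S2.3]{HN}, with the Mellin variable shifted by $1/2$. There are functions $G_\pm(s)$, depending only on $\pi$, which are holomorphic for $\mathrm{Re}(s)\geq0$ and of polynomial growth in vertical strips there, such that the following holds. Let $U$ be smooth and compactly supported in $(0,\infty)$, with Mellin transform $\tilde U$, and let $(a,c)=1$. Then
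\begin{align}\label{voronoi}
\sum_{n=1}^\infty\lambda(1,n)e\left(\frac{an}c\right)U\left(\frac nN\right)
=\sqrt N\sum_\pm\sum_{d|c}\sum_{n=1}^\infty\frac{\lambda(n,d)}{\sqrt{nd}}\Kl\left(\pm\bar a,n;\frac cd\right)U_\pm\left(\frac{nd^2N}{c^3}\right),
\end{align}
where, for any $\sigma\geq0$,
\begin{align}\label{transform}
U_\pm(y)=\frac1{2\pi i}\int_{(\sigma)}y^{-s}G_\pm(s)\tilde U(\tfrac12-s)\,\mathrm ds.
\end{align}

\subsection{Approximate functional equation}
By \cite[Theorem 5.3 and Proposition 5.4]{IK} we have
$$
|L(\tfrac12,\pi\otimes\chi)|\leq\sum_{i=1,2}\Bigl|\sum_{n=1}^\infty\frac{\lambda(1,n)\chi(n)}{\sqrt n}V_i\left(\frac n{M^{3/2}}\right)\Bigr|,
$$
where $y^jV_i^{(j)}(y)\ll_{j,B}(1+y)^{-B}$ for all $j,B\geq0$. Fix $0<\eta<1/100$. The terms with $n>M^{3/2+\eta}$ are negligible. A smooth partition of unity splits the rest into $O(\log M)$ sums
$$
\frac1{\sqrt N}\sum_{n=1}^\infty\lambda(1,n)\chi(n)V\left(\frac nN\right),\qquad N\leq M^{3/2+\eta},
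$$
with $V$ supported in $[1,2]$ and $V^{(j)}\ll_j1$. From now on $V$ denotes any such weight. If $N<M^{17/12}$, the sum is $O(M^{17/24+\varepsilon})$ by \eqref{rs}. Otherwise we insert
$$
\chi(n)=\frac1{g_{\bar\chi}}\;\sideset{}{^\star}\sum_{x\bmod M}\bar\chi(x)e\left(\frac{nx}M\right),
$$
where the Gauss sum $g_{\bar\chi}$ has absolute value $\sqrt M$. With
$$
A(\alpha)=\sum_{n=1}^\infty\lambda(1,n)e(n\alpha)V\left(\frac nN\right),
$$
the triangle inequality gives the following.

\begin{lemma}\label{lem-afe}
We have
$$
L(\tfrac12,\pi\otimes\chi)\ll M^{17/24+\varepsilon}+M^\varepsilon\sup\frac1{\sqrt{MN}}\;\sideset{}{^\star}\sum_{x\bmod M}\left|A\left(\frac xM\right)\right|,
$$
the supremum being over $M^{17/12}\leq N\leq M^{3/2+\eta}$ and the weights $V$ above.
\end{lemma}

\section{Approximation by fractions with factorable denominator}\label{approx}

Let $R$ and $S$ be real numbers with
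\begin{align}\label{ranges}
S\geq M^{1/12},\qquad RS\leq M,\qquad MS^2\leq N\leq MRS.
\end{align}
Let $\mathcal E$ be the set of reduced residues $x$ modulo $M$ for which
\begin{align}\label{close}
\left|\frac xM-\frac a{rs}\right|\leq\frac1N,\qquad R\leq r\leq2R,\qquad S\leq s\leq2S
\end{align}
has no solution in integers $a,r,s$. We will bound $|\mathcal E|$.

\subsection{Poisson summation}
Put $T=MRS/N$, so that $T\geq1$ and $ST\leq R$. Let $\mathcal P$ be the set of integer pairs $(s,t)$ with $S\leq s\leq2S$, $(s,M)=1$ and $1\leq t\leq T$. There are $S\phi(M)/M+O(\tau(M))$ choices of $s$, so $|\mathcal P|\gg STM^{-\varepsilon}$.

Take $x\in\mathcal E$ and $(s,t)\in\mathcal P$. No integer $r\in[R,2R]$ satisfies $xrs\equiv t\bmod M$, because $xrs=t+aM$ would imply \eqref{close}. Fix a smooth $w\geq0$ supported in $[1,2]$ with $\hat w(0)=1$. Poisson summation gives
$$
0=\frac MR\sum_{r\equiv t\bar s\bar x\bmod M}w\left(\frac rR\right)=1+\sum_{h\neq0}\hat w\left(\frac{hR}M\right)e\left(\frac{ht\bar s\bar x}M\right).
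$$
The terms with $|h|>H=M^{1+\varepsilon}/R$ contribute less than $1/2$ in absolute value. Summing over $x\in\mathcal E$ and $(s,t)\in\mathcal P$, we deduce that
\begin{align}\label{exc}
\tfrac12|\mathcal E||\mathcal P|\leq\sum_{y\bmod M}\rho(y)\Bigl|\sum_{x\in\mathcal E}e\left(\frac{y\bar x}M\right)\Bigr|.
\end{align}
Here $\rho(y)$ counts the triples with $0<|h|\leq H$, $(s,t)\in\mathcal P$ and $ht\bar s\equiv y\bmod M$.

\subsection{Cauchy's inequality}
The sum $\sum_y\rho(y)^2$ counts the solutions of $hts'\equiv h't's\bmod M$. Both sides are non-zero integers of size at most $2HST\leq2M^{1+\varepsilon}$. So $(h,t,s')$ leaves $O(M^\varepsilon)$ values for the product $h't's$, and each value has $O(M^\varepsilon)$ factorizations. Hence $\sum_y\rho(y)^2\ll HSTM^\varepsilon$. Applying Cauchy's inequality and Parseval's identity to \eqref{exc}, we get
$$
|\mathcal E|^2|\mathcal P|^2\ll HSTM^\varepsilon\cdot M|\mathcal E|.
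$$
Thus $|\mathcal E|\ll M^{2+\varepsilon}/(RST)$, and it remains to insert the value of $T$.

\begin{lemma}\label{lem-approx}
Assume \eqref{ranges}. Then \eqref{close} is soluble for all but $O(M^{1+\varepsilon}N/(RS)^2)$ of the reduced residues $x$ modulo $M$.
\end{lemma}

\section{A large sieve inequality for Kloosterman sums}

Let $a_j/k_j$, for $1\leq j\leq J$, be reduced fractions which are distinct modulo $1$. Suppose that the least common multiples satisfy $[k_i,k_j]\leq L$ for all $i,j$. Let $Y>0$, and let $z_j$ be complex numbers with $\sum|z_j|^2=1$. We will estimate
$$
\Theta=\sum_{n\in\mathbb Z}F\left(\frac nY\right)\Bigl|\sum_jz_j\Kl(a_j,n;k_j)\Bigr|^2,\qquad F(x)=\left(\frac{\sin x}x\right)^2.
$$
Note that $F\gg1$ on $[0,1]$, and that $\hat F$ is even, bounded and supported in $[-1,1]$.

\subsection{Poisson summation and the zero frequency}
Open the square and the Kloosterman sums, and apply Poisson summation to $n$. This gives
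\begin{align}\label{theta}
\Theta=Y\sum_{i,j}\frac{z_i\bar z_j}{\sqrt{k_ik_j}}\sum_{\Delta\in\mathbb Z}\hat F\left(\frac{Y\Delta}{k_ik_j}\right)\mathfrak C_{ij}(\Delta).
\end{align}
Here, with $(a,k,a',k')$ standing for $(a_i,k_i,a_j,k_j)$,
$$
\mathfrak C_{ij}(\Delta)=\sum_{\substack{xk'-x'k=\Delta\\(x,k)=(x',k')=1}}e\left(\frac{a\bar x}k-\frac{a'\overline{x'}}{k'}\right),
$$
and the integer pairs $(x,x')$ are taken modulo translation by $(k,k')$.

If $\Delta=0$, then $k=k'$ and $x=x'$. So the zero frequency contributes
$$
Y\hat F(0)\sum_k\frac1k\;\sideset{}{^\star}\sum_{x\bmod k}\Bigl|\sum_{j:\,k_j=k}z_je\left(\frac{a_j\bar x}k\right)\Bigr|^2\leq Y\hat F(0).
$$
The inequality follows by letting $\bar x$ run over all residues and using orthogonality.

\subsection{Reciprocity}
Changing the signs of $x$ and $x'$ shows that $|\mathfrak C_{ij}(-\Delta)|=|\mathfrak C_{ij}(\Delta)|$, so let $\Delta>0$. For each reduced residue $x$ modulo $k$, fix a matrix $\gamma=\left(\begin{smallmatrix}x&*\\k&y\end{smallmatrix}\right)\in SL(2,\mathbb Z)$. Then $y\equiv\bar x$ also runs over the reduced residues modulo $k$. The conditions $(x',k')=1$ and $xk'-x'k=\Delta$ say exactly that
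$$
\begin{pmatrix}x'\\k'\end{pmatrix}=\gamma\begin{pmatrix}u\\\Delta\end{pmatrix}\quad\text{for an integer $u$ with }(u,\Delta)=1.
$$
Hence the terms of $\mathfrak C_{ij}(\Delta)$ correspond bijectively to the solutions of
\begin{align}\label{param}
ku+\Delta y=k',\qquad(u,\Delta)=(y,k)=1,
\end{align}
taken modulo $(u,y)\mapsto(u+\Delta,y-k)$.

Next choose $\delta=\left(\begin{smallmatrix}u&*\\\Delta&\bar u\end{smallmatrix}\right)\in SL(2,\mathbb Z)$. Then $\gamma\delta=\left(\begin{smallmatrix}x'&*\\k'&y'\end{smallmatrix}\right)$ with $y'\equiv\overline{x'}\bmod k'$. The lower left entry of $\gamma=(\gamma\delta)\delta^{-1}$ gives $k=k'\bar u-\Delta y'$. Together with \eqref{param}, this yields
$$
\frac yk=-\frac u\Delta+\frac{k'}{k\Delta},\qquad\frac{y'}{k'}=\frac{\bar u}\Delta-\frac k{k'\Delta}.
$$
The last term in each identity does not depend on $u$. Detecting $(y,k)=1$ by M\"obius inversion, we obtain
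\begin{align}\label{after-recip}
|\mathfrak C_{ij}(\Delta)|\leq\sum_{f|k}\;\Bigl|\sideset{}{^\star}\sum_{\substack{u\bmod\Delta\\ku\equiv k'\bmod f\Delta}}e\left(\frac{au+a'\bar u}\Delta\right)\Bigr|.
\end{align}

\subsection{The non-zero frequencies}
Let $g=(k,k')$, and write $\Delta=\Delta_1\Delta_2$ with $\Delta_1|g^\infty$ and $(\Delta_2,g)=1$. If the congruence in \eqref{after-recip} is soluble, then $D=(k,f\Delta)$ divides $k'$, and so $f\,|\,D\,|\,g$. The solutions form one class $u_0$ modulo $\Delta/(D/f)$. As $D/f$ divides $g$, this modulus is $m\Delta_2$ for some $m|\Delta_1$.

In particular $u$ is fixed modulo $\Delta_2$, and by the Chinese remainder theorem only a sum modulo $\Delta_1$ remains. We detect $u\equiv u_0\bmod m$ with additive characters. Then the inner sum in \eqref{after-recip} has absolute value at most
$$
\frac{\sqrt{\Delta_1}}m\sum_{\nu\bmod m}\left|\Kl\left(a'\bar\Delta_2,\;a\bar\Delta_2+\nu\Delta_1/m;\;\Delta_1\right)\right|.
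$$
Every prime factor of $\Delta_1$ divides $k'$, so $(a',\Delta_1)=1$ and \eqref{weil} applies. Therefore
$$
|\mathfrak C_{ij}(\Delta)|\leq\tau(k)\tau(\Delta_1)\sqrt{\Delta_1}.
$$

The sum $\mathfrak C_{ij}(\Delta)$ is empty unless $g|\Delta$, and in that case $\Delta_1=g\ell$ with $\ell|g^\infty$. A given $\ell$ arises from at most $2kk'/(Yg\ell)$ integers $\Delta$ with $0<|\Delta|\leq kk'/Y$. It follows that
$$
\frac Y{\sqrt{kk'}}\sum_{0<|\Delta|\leq kk'/Y}|\mathfrak C_{ij}(\Delta)|\ll\tau(k)\tau(g)\sqrt{\frac{kk'}g}\;\sum_{\ell|g^\infty}\frac{\tau(\ell)}{\sqrt\ell}\ll L^{1/2+\varepsilon},
$$
since $kk'/g\leq L$ and the sum over $\ell$ equals $\prod_{p|g}(1-p^{-1/2})^{-2}\ll g^\varepsilon$.

Insert this in \eqref{theta} and use $(\sum|z_j|)^2\leq J$. We find that $\Theta\ll Y+JL^{1/2+\varepsilon}$. This bounds the squared operator norm of the matrix $(\Kl(a_j,n;k_j))$, where $1\leq n\leq Y$ and $1\leq j\leq J$. The transpose has the same norm.

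\begin{lemma}\label{lem-sieve}
Let $a_1/k_1,\dots,a_J/k_J$ be reduced fractions, distinct modulo $1$, with $[k_i,k_j]\leq L$ for all $i,j$. For any $Y>0$ and any complex numbers $b_n$, we have
$$
\sum_{j=1}^J\Bigl|\sum_{1\leq n\leq Y}b_n\Kl(a_j,n;k_j)\Bigr|^2\ll\left(Y+JL^{1/2+\varepsilon}\right)\sum_{1\leq n\leq Y}|b_n|^2.
$$
\end{lemma}

\section{Additive twists in mean square}

Let $1\leq C,L,N\leq M^2$. Let $a_j/c_j$, for $1\leq j\leq J$, be reduced fractions, distinct modulo $1$, with $c_j\leq C$ and $[c_i,c_j]\leq L$. We will bound $\sum|A(\alpha_j)|^2$, where $\alpha_j=a_j/c_j+\beta_j$ and $|\beta_j|\leq1/N$.

\subsection{Voronoi summation}
Apply \eqref{voronoi} to $A(\alpha_j)$ with $U(y)=V(y)e(\beta_jNy)$. Each derivative of $U$ is bounded uniformly in $j$. So $G_\pm(s)\tilde U(\frac12-s)$ decays rapidly on every line $\mathrm{Re}(s)=\sigma\geq0$, again uniformly in $j$.

Put $Y=M^\varepsilon C^3/N$. Taking $\sigma$ large in \eqref{transform}, we see that the terms with $nd^2>Y$ contribute $O(1)$. For the other terms we take $\sigma=0$. This gives
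$$
A(\alpha_j)\ll1+\sqrt N\sum_\pm\sum_{d|c_j}\int_{\mathbb R}|B_j^\pm(d,t)|\frac{\mathrm dt}{1+t^2},
$$
where
$$
B_j^\pm(d,t)=\sum_{n\leq Y/d^2}\frac{\lambda(n,d)}{n^{it}\sqrt{nd}}\Kl\left(\pm\bar a_j,n;\frac{c_j}d\right).
$$
By Cauchy's inequality and the divisor bound,
\begin{align}\label{mean}
\sum_j|A(\alpha_j)|^2\ll J+NM^\varepsilon\sup_{\pm,\,t}\;\sum_{d}\;\sum_{j:\,d|c_j}|B_j^\pm(d,t)|^2.
\end{align}

\subsection{Application of the large sieve}
Fix $d$, $t$ and the sign. The reduced fraction $\pm\bar a_j/(c_j/d)$, taken modulo $1$, determines $c_j$ and the class of $a_j$ modulo $c_j/d$. So it occurs for at most $d$ indices $j$. We may thus split the indices with $d|c_j$ into $d$ families, in each of which these fractions are distinct. Applying Lemma~\ref{lem-sieve} to each family and adding, we get
$$
\sum_{j:\,d|c_j}|B_j^\pm(d,t)|^2\ll\left(d\cdot\frac Y{d^2}+JL^{1/2+\varepsilon}\right)\sum_{n\leq Y/d^2}\frac{|\lambda(n,d)|^2}{nd}.
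$$
By \eqref{rs2} the sum of this over $d$ is $O(M^\varepsilon(Y+JL^{1/2}))$. Returning to \eqref{mean}, we have proved the following.

\begin{lemma}\label{lem-mean}
Let $1\leq C,L,N\leq M^2$. Let $a_1/c_1,\dots,a_J/c_J$ be reduced fractions, distinct modulo $1$, with $c_j\leq C$ and $[c_i,c_j]\leq L$ for all $i,j$. If $|\alpha_j-a_j/c_j|\leq1/N$ for each $j$, then
$$
\sum_{j=1}^J|A(\alpha_j)|^2\ll M^\varepsilon\left(C^3+JNL^{1/2}\right).
$$
\end{lemma}

\section{Conclusion}

Let $M^{17/12}\leq N\leq M^{3/2+\eta}$. List the numbers $|A(x/M)|$, for $x$ a reduced residue modulo $M$, as $A_1\geq A_2\geq\dots\geq A_{\phi(M)}$. Parseval's identity, Cauchy's inequality and \eqref{rs} give
$$
\sum_KA_K^2\leq M\sum_{b\bmod M}\Bigl|\sum_{n\equiv b\bmod M}\lambda(1,n)V\left(\frac nN\right)\Bigr|^2\ll N^{2+\varepsilon}.
$$
Hence
\begin{align}\label{top}
\sum_{K\leq M^{11/12}}A_K\ll M^{11/24}N^{1+\varepsilon}\ll\sqrt N\,M^{29/24+\eta}.
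\end{align}

Now fix $K$ with $M^{11/12}<K\leq\phi(M)$, and define $R$ and $S$ by
$$
S=\frac{M^{13/12}}K,\qquad RS=M^\eta\sqrt{\frac{MN}K}.
$$
Then $M^{1/12}\leq S\leq M^{1/6}$ and $\sqrt N\leq RS\leq M^{19/24+2\eta}$, so \eqref{ranges} holds. Lemma~\ref{lem-approx}, with $\varepsilon=\eta$, allows only $O(KM^{-\eta})$ exceptions. So \eqref{close} is soluble for at least half of the $K$ residues that give $A_1,\dots,A_K$. Choose one solution $(a,r,s)$ for each of these, and let $\mathcal X_r$ be the set of those $x$ with a given value of $r$.

The fractions $a/rs$ attached to different $x$ are distinct modulo $1$, since $2/N<1/M$. Write those coming from $\mathcal X_r$ in lowest terms. Their denominators are at most $4RS$, and the least common multiple of two of them divides a number $rss'\leq8RS^2$. So Lemma~\ref{lem-mean} applies to each $\mathcal X_r$, with $C=4RS$ and $L=8RS^2$. It gives
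$$
\frac K2A_K^2\leq\sum_{R\leq r\leq2R}\;\sum_{x\in\mathcal X_r}\left|A\left(\frac xM\right)\right|^2\ll M^\varepsilon\left(R^4S^3+KNR^{1/2}S\right).
$$
We insert the values of $R$ and $S$, and use $K\leq M$ and $N\leq M^{3/2+\eta}$. The result is
$$
(KA_K)^2\ll M^{4\eta+\varepsilon}\left(N^2M^{11/12}+(KN)^{5/4}M^{19/24}\right)\ll NM^{29/12+6\eta}.
$$
Thus $A_K\ll K^{-1}\sqrt N\,M^{29/24+3\eta}$. Summing over $K$ and adding \eqref{top}, we arrive at
$$
\sideset{}{^\star}\sum_{x\bmod M}\left|A\left(\frac xM\right)\right|\ll\sqrt N\,M^{29/24+4\eta}.
$$
Lemma~\ref{lem-afe} now gives $L(\frac12,\pi\otimes\chi)\ll_{\pi,\eta}M^{17/24+5\eta}$. Since $\frac{17}{24}=\frac34-\frac1{24}$ and $\eta$ can be arbitrarily small, Theorem~\ref{mthm} follows.

\end{document}
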